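\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\mst}{\operatorname{mst}}
\newcommand{\har}{\operatorname{har}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\pa}{\operatorname{par}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\down}{\operatorname{down}}
\newcommand{\up}{\operatorname{up}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\leaf}{\operatorname{leaf}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
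\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}

\title{Breaking the Barrier of 2 in Near-Linear Time:\\
$\ln 4+\eps$ Approximation for Steiner Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Steiner Tree problem asks for a cheapest subgraph connecting a given set of
terminals in an edge-weighted graph. In polynomial time it can be approximated
within $\ln 4+\eps<1.39$ [Byrka, Grandoni, Rothvo{\ss}, and Sanit\`a, 2010]. In
near-linear time, the best ratio known to us has remained $2$ since
[Mehlhorn, 1988].

In this paper, we close the gap between these two guarantees. For every fixed
$\eps>0$, we give a randomized $(\ln 4+\eps)$-approximation algorithm that runs
in $O(m\,\mathrm{polylog}\,n)$ time on graphs with $n$ vertices and $m$ edges.

Our main tool is the boost action, which [Ahmadi, Gholami, Hajiaghayi,
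Jabbarzade, and Mahdavi, 2025] introduced to beat the factor $2$ for Steiner
Forest. We use boosts to save time. We prove that polylogarithmically many
shortest-path computations either find many independent improvements, or find a
small set of vertices whose boosting reduces every improvement to a simpler one.
\end{abstract}

\section{Introduction}

The Steiner Tree problem is one of the basic problems of network design. The
input is a connected undirected graph $G=(V,E,c)$ with $n$ vertices, $m$ edges,
and costs $c:E\to\mathbb{R}_{\ge0}$, together with a set $R\subseteq V$ of
terminals. The goal is a tree of minimum cost that contains all terminals. In
this work, we show that the factor $2$ can be beaten in time nearly linear in
the size of the graph.

A minimum spanning tree of the terminals in the shortest-path metric is a
$2$-approximation~\cite{KMB81}. Zelikovsky obtained the first better ratio,
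$11/6$~\cite{Zel93a}. Karpinski and Zelikovsky~\cite{KZ97} and Robins and
Zelikovsky~\cite{RZ05} lowered it to $1.65$ and $1.55$. Byrka, Grandoni,
Rothvo{\ss}, and Sanit\`a~\cite{BGRS13} reached $\ln4+\eps$ by LP rounding, and
Traub and Zenklusen~\cite{TZ22} matched this ratio by local search. Unless
$\mathrm{P}=\mathrm{NP}$, no ratio below $96/95$ is possible~\cite{CC08}.

These improvements are expensive. Mehlhorn~\cite{Meh88} implemented the
$2$-approximation in $O(m+n\log n)$ time. In contrast, Zelikovsky's faster
implementation of the ratio $11/6$ takes $O(|R|(m+n|R|+n\log n))$
time~\cite{Zel93b}. The algorithms with ratio $\ln4+\eps$ examine all sets of up
to $k$ terminals, where $k$ is exponential in $1/\eps$. This leaves a natural
question: \emph{can any ratio below $2$ be achieved in near-linear time?} We know
of no earlier algorithm that does so, even in time $m^{1+o(1)}$.

Recently, Ahmadi, Gholami, Hajiaghayi, Jabbarzade, and Mahdavi~\cite{AGHJM25}
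gave the first better-than-$2$ approximation for Steiner Forest, and with it a
new $1.943$-approximation for Steiner Tree. Their local search judges a move by
how much it lowers the total growth of the moats. Its move is the \emph{boost}:
a vertex with no demand of its own is made active, at a \emph{loss} that the
resulting \emph{win} has to pay for. Their concern is the ratio, and they ask
only that the running time be polynomial. We show that boosts also remove the
main obstacle to a fast algorithm.

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, there is a randomized algorithm for the Steiner Tree
problem that runs in time $O(m(\log n)^{C})$, where $C$ depends only on $\eps$.
It always returns a Steiner tree, and with high probability the cost of this
tree is at most $\ln4+\eps$ times the optimum.
\end{theorem}

The theorem improves the running time at which $\ln 4+\eps$ is available, and
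does not improve that ratio itself. Our exponent is $C=2^{O(1/\eps)}$, so we make
no claim of practical efficiency.

\paragraph{Other related works.}
The moat growing algorithm of~\cite{AKR95,GW95} has a near-linear time
implementation with ratio $2+o(1)$~\cite{CHLP01}. Gupta and Traub~\cite{GT26}
improved the ratio of~\cite{AGHJM25} for Steiner Forest to $1.994$ by contracting
components that lower the total growth. Extensions of moat growing also show that
the bidirected cut relaxation for Steiner Tree has integrality gap below
$2$~\cite{BGT24,PT26}.

A separate line of work gives the algorithm query access to a metric and asks
only for the cost of the tree. There, a ratio below $2$ is possible with $o(n^2)$
queries~\cite{CKT23,MRTV25}, while any fixed ratio below $5/3$ needs
$\Omega(n^2)$ queries~\cite{CKT23}. Hence the running time in
Theorem~\ref{thm:main} is optimal up to logarithmic factors even on complete
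metric graphs.

\section{Algorithms and Intuition}

Our algorithm is a local search. It maintains a \emph{state}, which consists of a
solution of cost $c(F)$ and a tree that records why each part of the solution is
needed. Each round makes many local improvements at once and lowers a potential
by a $1/\mathrm{polylog}\,n$ fraction of the optimum. A round consists of
polylogarithmically many runs of Dijkstra's algorithm.
Algorithm~\ref{alg:main} gives the outline. Its terms are defined in
Sections~\ref{sec:moats} and~\ref{sec:local}, the procedure \textsc{Search} in
Section~\ref{sec:pack}, and the polylogarithmic threshold $\Gamma$ in
Section~\ref{sec:final}.

\begin{algorithm}[ht]
\caption{Main Algorithm}\label{alg:main}
\textbf{Input:} A graph $G=(V,E,c)$ and terminals $R$.\\
\textbf{Output:} A Steiner tree for $R$.
\begin{algorithmic}[1]
\State Build the initial state from a minimum spanning tree of $R$ in the
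shortest-path metric
\Loop
  \For{every scale $\Delta\in\cD$ and every pattern $P\in\cP$}
    \For{$\Theta(\log n)$ independent labelings of the moats}
      \State Run $\textsc{Search}(P,Z)$, where $Z$ is the set of bases
    \EndFor
  \EndFor
  \If{some valid move $(Q,\cM,Z')$ was found, at a scale $\Delta$ with
  $|\cM|\Delta\ge c(F)/\Gamma$}
    \State Apply one such move
  \Else
    \State \Return a Steiner tree of cost at most $c(F)$
    \Comment{Lemma~\ref{lm:state}}
  \EndIf
\EndLoop
\end{algorithmic}
\end{algorithm}

\subsection{Overview of Techniques}

\paragraph{Moats and Win.}
We take the state and the potential from Traub and Zenklusen~\cite{TZ22}, who
build on the witness trees of~\cite{BGRS13}. We grow moats along the witness tree
and, as in~\cite{AGHJM25}, measure the win of a move by the decrease in their
total growth. This makes the win easy to certify: joining $j$ distinct moats to
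moats other than these lowers the number of moats by at least $j$.

\paragraph{Patterns and Labels.}
Suppose the current solution is expensive. We assign the growth to terminals by
priority, again as in~\cite{AGHJM25}, and cut an optimal solution into small
components~\cite{BD97}. After rounding, many components have the same shape,
edge lengths, and assigned values. We call this data a \emph{pattern}. A random
labeling of the moats, in the spirit of color-coding~\cite{AYZ95}, then reduces
our task to finding many copies of the pattern whose leaves lie in different
moats.

\paragraph{The Hub Obstacle.}
One copy can be found by a constant number of shortest-path
computations~\cite{DW71}. Finding many is harder. Suppose a vertex $h$ is close
to a very large number of moats. Many copies may pass through $h$, but a
shortest-path computation tells $h$ about only one nearest source. All the copies
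that it produces through $h$ then compete for the same moat.

\paragraph{Boosts.}
Such a vertex is exactly the kind that is worth boosting. We make $h$ a terminal,
and the loss is its distance to the present terminals. We only use patterns in
which every branch pays for itself. The branches near $h$ can therefore be
attached to $h$ one by one, and their total win is far larger than the loss.
Turning Steiner vertices into terminals at a small loss also appears
in~\cite{KZ97,RZ05}, where it serves to improve the ratio.

\paragraph{Pack or Boost.}
Our main new statement is Lemma~\ref{lm:pob}. It computes a packing of copies and
a set of hubs. The number of hubs exceeds the size of the packing by at most a
polylogarithmic factor, and every copy has a proper branch within reach of a hub.
If the packing is large, we use it. Otherwise the hubs are few enough to boost,
and we continue with a shorter pattern. The proof uses Cohen's size
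estimation~\cite{Coh97} and a sampling scheme in the style of parallel set
cover~\cite{BRS94}.

\section{Preliminaries}

\paragraph{Graph Notation.}
We write $d(u,v)$ for the distance in $G$. The distance between two vertex sets is
the least distance between their members, and is infinite if a set is empty. For
$X\subseteq V$, let $\opt(X)$ be the least cost of a tree in $G$ containing $X$,
and let $\mst(X)$ be the cost of a minimum spanning tree of $X$ under $d$. One run
of Dijkstra's algorithm from a set $X$ gives every vertex its distance to $X$ and
a nearest vertex of $X$. We write $\har(j)=1+\frac12+\dots+\frac1j$, with
$\har(0)=0$.

\paragraph{Parameters.}
Fix $0<\eps\le1/20$. We prove the ratio $\ln4+O(\eps)$, and
Theorem~\ref{thm:main} follows by rescaling $\eps$. Set
\[
k=2^{\lceil1/\eps\rceil},\qquad \gamma=(1+\eps)\ln4,\qquad
B=\lceil 8k/\eps\rceil,\qquad \delta=\frac{\eps^2}{8B}.
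\]
Note that $1<\gamma<3/2$. Constants in running times and sizes may depend on
$\eps$, and $\Ot(m)$ means $O(m(\log n)^{O(1)})$. Arithmetic operations take unit
time. An event holds \emph{with high probability} if it fails with probability at
most $n^{-b}$, for a constant $b$ that we may choose freely. Every call of a
randomized routine uses fresh randomness.

\paragraph{Known Results.}
We use two published theorems.

\begin{theorem}[Mehlhorn~\cite{Meh88}]\label{thm:meh}
Given $X\subseteq V$, one can compute in $O(m+n\log n)$ time a minimum spanning
tree of $X$ under $d$, and a tree in $G$ that contains $X$ and costs at most
$\mst(X)$. Moreover, $\mst(X)\le2\opt(X)$.
\end{theorem}

\begin{theorem}[Borchers and Du~\cite{BD97}]\label{thm:bd}
For every $X\subseteq V$ there are sets $K_1,K_2,\ldots\subseteq X$, each of size
at most $k$, that form a connected hypergraph on $X$ and satisfy
$\sum_j\opt(K_j)\le(1+1/\lfloor\log_2k\rfloor)\opt(X)$.
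\end{theorem}

For our choice of $k$, the last factor is at most $1+\eps$. We assume
$\opt(R)>0$, since otherwise Theorem~\ref{thm:meh} solves the instance.

\section{Moat Growing on a Witness Tree}\label{sec:moats}

This section defines states, their moats, and patterns. Its two lemmas are due
to~\cite{BGRS13,TZ22}, and we include the short proofs.

\subsection{States and Moats}

A \emph{link} $f$ has two endpoints in $V$ and a price $c(f)$ that is at least
their distance. We allow parallel links and loops.

\begin{definition}[State]
A \emph{state} consists of a terminal set $X$ with $R\subseteq X\subseteq V$, a
tree $S$ with vertex set $X$, and a \emph{route} for each edge $e\in S$. The route
is a walk between the ends of $e$ that consists of fewer than $2k$ distinct links.
The edges of $S$ are called \emph{witness edges} and need not be edges of $G$.

Let $F$ be the set of links that lie on some route, and let $W_f$ be the set of
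witness edges whose route uses $f$. The \emph{weight} of a witness edge and the
\emph{potential} of the state are
\[
w(e)=\sum_{f:\,e\in W_f}\frac{c(f)}{|W_f|},\qquad
\Phi=\sum_{f\in F}\har(|W_f|)\,c(f).
\]
\end{definition}

A state has size $O(n)$ and satisfies $w(S)=c(F)\le\Phi$. In the initial state,
$X=R$ and $S$ is the spanning tree of Theorem~\ref{thm:meh}. Each route is a
single link, priced at the distance between its ends. Thus the initial potential
is at most $2\opt(R)$.

\begin{lemma}\label{lm:state}
In every state, $\opt(R)\le\opt(X)\le c(F)$, and a Steiner tree for $R$ of cost at
most $c(F)$ can be computed in $\Ot(m)$ time. Deleting a set $S^-$ of witness
edges, together with their routes, lowers $\Phi$ by at least $w(S^-)$.
\end{lemma}
\begin{proof}
The links of $F$ form a connected graph on a set $X'\supseteq X$, so
$\mst(X')\le c(F)$. Apply Theorem~\ref{thm:meh} to $X'$. For the last claim,
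$\har(j)-\har(j-i)\ge i/j$. Hence the term of $f$ falls by at least
$c(f)|W_f\cap S^-|/|W_f|$, and these amounts sum to $w(S^-)$.
\end{proof}

\begin{definition}[Moats]
For $t>0$, the \emph{$t$-moats} are the connected components of the forest
$(X,\{e\in S: w(e)<t\})$. Their number is $N(t)$.
\end{definition}

Moats only merge as $t$ increases. Exactly $N(t)-1$ edges of $S$ have weight at
least $t$. Therefore the \emph{total growth} is
\begin{equation}\label{eq:growth}
\int_0^\infty (N(t)-1)\,dt=w(S)=c(F).
\end{equation}

\subsection{Patterns}

\begin{definition}[Pattern]
A \emph{pattern} $P$ is a rooted tree whose root has exactly one child, called
$\tp$. Every other node is either a \emph{leaf} or an \emph{inner node} with
exactly two children. Each non-root node $x$ has an integer \emph{length}
$\ell_x\ge0$, which belongs to the edge from $x$ to its parent $\pa(x)$. Each leaf
$x$ has an integer \emph{level} $\lambda_x\ge1$. We write $\len(P)$ for the sum of
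the lengths and $\val(P)$ for the sum of the levels.

The \emph{branch} $P_x$ is the pattern formed by $x$, its descendants, and the
root $\pa(x)$. The pattern is \emph{profitable} if $\val(P_x)\ge\gamma\len(P_x)$
for every non-root node $x$.
\end{definition}

Let $\cP$ be the set of profitable patterns with fewer than $k$ leaves and value
at most $B$. These patterns have fewer than $2k$ edges and total length at most
$B$. So $\cP$ has constant size, and it is closed under taking branches. Lengths
and levels are measured in units of a \emph{scale} $\Delta$ from the set
\[
\cD=\{c(F)/2^i:\ i\in\mathbb{Z}_{\ge0},\ 2^i\le Bn/\eps\},
\qquad |\cD|=O(\log n).
\]

The next lemma is the source of the constant $\ln4$.

\begin{lemma}\label{lm:witness}
For every pattern $Q$ there is a tree on its root and leaves with the following
property. Route each edge of this tree along the path in $Q$ between its ends, and
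let $n_x$ routes use the edge above $x$. Then
$\sum_x\har(n_x)\ell_x\le\ln4\cdot\len(Q)$.
\end{lemma}
\begin{proof}
Each inner node independently marks one of its two child edges, uniformly at
random. Let $\leaf(x)$ be the leaf reached from $x$ by following marked edges
downward. Join the root to $\leaf(\tp)$. For each inner node $x$ whose unmarked
edge leads to $y$, join $\leaf(x)$ to $\leaf(y)$. By induction, the edges created
in the subtree of $x$ form a tree on the leaves of that subtree. So we obtain a
tree on the root and all leaves.

Walk upward from $x$, and let $j$ be the number of marked edges before the first
unmarked one. The edge at the root is unmarked. The only leaf in the subtree of
$x$ that is joined to anything outside it is $\leaf(x)$. It receives one such edge
for each of the $j$ marked edges and one for the unmarked edge. Thus $n_x=j+1$.
Since $\Pr[j\ge i]\le2^{-i}$,
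\[
\mathbb{E}[\har(n_x)]\le\sum_{i\ge0}\frac{2^{-i}}{i+1}=\ln4 .
\]
Some outcome of the marking is at least as good as the expectation.
\end{proof}

We find such a tree for each pattern of $\cP$ by exhaustive search.

\section{Local Search}\label{sec:local}

We now define the moves. Fix a state, a scale $\Delta\in\cD$, and a pattern
$P\in\cP$.

\subsection{Algorithm}

\begin{definition}[Labeling, Bases, and Sites]
A \emph{labeling} gives each $i\Delta$-moat, for each $i\in\{1,\dots,B\}$, a label
chosen uniformly from the root and the leaves of $P$. All choices are independent,
also for a set that is a moat at several levels $i$.

A terminal is a \emph{base} if its $i\Delta$-moat has the root as its label for
all $i\le B$. It is \emph{admissible} for a leaf $x$ if its $i\Delta$-moat has
label $x$ for all $i\le\lambda_x$. A \emph{site} of a leaf $x$ is the set of all
terminals admissible for $x$ in one $\lambda_x\Delta$-moat, provided this set is
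nonempty. The sites of an inner node are the single vertices of $G$.
\end{definition}

The sites of any one node are disjoint, so there are at most $n$ of them.

\begin{definition}[Embedding and Packing]
Let $Q$ be a branch of $P$, possibly $P$ itself, and let $Z\subseteq V$ be a set
of \emph{anchors}. An \emph{embedding} of $(Q,Z)$ assigns a site $\varphi(x)$ to
every non-root node $x$ of $Q$ so that
\[
d(Z,\varphi(\tp))\le\ell_{\tp}\Delta
\quad\text{and}\quad
d(\varphi(\pa(x)),\varphi(x))\le\ell_x\Delta\ \text{ for } x\ne\tp .
\]
Here $\tp$ refers to $Q$. A \emph{packing} is a set of embeddings in which no two
assign the same site to the same leaf.
\end{definition}

Each embedding that we compute comes with an anchor in $Z$, and a terminal in each
leaf site, that satisfy these distance bounds. They are the nearest vertices
reported by Dijkstra's algorithm. In this way every node of $Q$, including the
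root, is placed at a vertex of $G$.

\begin{definition}[Valid Move]
A \emph{move} is a triple $(Q,\cM,Z)$, where $\cM$ is a packing of $(Q,Z)$. It is
\emph{valid} in either of two cases.
\begin{itemize}
\item $Z$ is the set of bases. In this case we put $H=\emptyset$.
\item $|Z|\le\delta|\cM|$, and $d(h,X)\le B\Delta$ for all $h\in Z$. In this case
we put $H=Z$.
\end{itemize}
The \emph{loss} of the move is $\sum_{h\in H}d(h,X)$.
\end{definition}

A valid move is applied in three steps.
\begin{enumerate}
\item \emph{Boost.} Make each $h\in H\setminus X$ a terminal. Attach it as a leaf
of $S$ to a nearest old terminal. The route is one new link, priced at their
distance.
\item \emph{Add.} For each embedding in $\cM$, create a new link of price
$\ell_x\Delta$ for every edge $\{x,\pa(x)\}$ of $Q$. Create new witness edges and
routes according to Lemma~\ref{lm:witness}.
\item \emph{Drop.} Run Kruskal's algorithm. Scan the witness edges from Step~2
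first, and then the edges of $S$ in order of increasing weight. The resulting
spanning tree is the new witness tree. Delete all other witness edges and their
routes.
\end{enumerate}
These steps take $\Ot(m)$ time and produce a state.

\subsection{Analysis of Local Search}

The next lemma shows that the win of a valid move covers both the new links and
the loss.

\begin{lemma}\label{lm:move}
A valid move $(Q,\cM,Z)$ lowers $\Phi$ by at least $\eps|\cM|\Delta/4$. It raises
$\opt(X)$ by at most $\eps$ times the decrease of $\Phi$.
\end{lemma}
\begin{proof}
Write $M=|\cM|$. Step~1 raises each of $\Phi$ and $\opt(X)$ by at most the loss,
which is at most $B|H|\Delta$. It does not change the weights of old witness
edges, and it merges no old moats. From now on, $S$ and $N(t)$ refer to the state
after Step~1. By Lemma~\ref{lm:witness} and profitability, Step~2 raises $\Phi$ by
at most
\[
M\ln4\cdot\len(Q)\Delta\le M\val(Q)\Delta/(1+\eps).
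\]

Let $S^-$ be the set of edges of $S$ deleted in Step~3. Its weight is the
\emph{win} of the move. Let $N'(t)$ be the number of components that remain when
the $t$-moats are joined by the witness edges from Step~2. Kruskal's algorithm
keeps exactly $N'(t)-1$ of the $N(t)-1$ edges of $S$ that have weight at least
$t$. So $S^-$ has $N(t)-N'(t)$ edges of weight at least $t$, and
\begin{equation}\label{eq:win}
w(S^-)\ge\Delta\sum_{i=1}^{B}\bigl(N(i\Delta)-N'(i\Delta)\bigr).
\end{equation}

Fix $i\le B$, and let $a_i$ be the number of leaves of $Q$ with level at least
$i$. The embeddings place $Ma_i$ terminals at these leaves, and these terminals lie
in distinct $i\Delta$-moats. Indeed, terminals placed at different leaves lie in
moats with different labels. Terminals placed at the same leaf $x$ lie in
different $\lambda_x\Delta$-moats, and hence in different $i\Delta$-moats.

None of these $Ma_i$ moats contains a base, and at most $|H|$ of them meet $H$. So
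at least $Ma_i-|H|$ of them contain no anchor. Each of those is joined in Step~2
to a moat that does contain an anchor. Therefore
$N(i\Delta)-N'(i\Delta)\ge Ma_i-|H|$. As $\sum_ia_i=\val(Q)$,
inequality~\eqref{eq:win} gives $w(S^-)\ge(M\val(Q)-B|H|)\Delta$.

By Lemma~\ref{lm:state}, Step~3 lowers $\Phi$ by at least $w(S^-)$. Deleting
witness edges from Step~2 can only lower it further. The net decrease is at least
\[
\frac{\eps}{1+\eps}M\val(Q)\Delta-2B|H|\Delta
\ \ge\ \frac{\eps}{2}M\Delta-\frac{\eps^2}{4}M\Delta
\ \ge\ \frac{\eps}{4}M\Delta ,
\]
where we used $\val(Q)\ge1$ and $|H|\le\delta M$. Finally, the loss is at most
$B|H|\Delta\le\eps^2M\Delta/8$, which is at most $\eps$ times this decrease.
\end{proof}

\section{Structural Results on Local Minima}\label{sec:structure}

Call a state \emph{expensive} if
\begin{equation}\label{eq:expensive}
(1-3\eps)\,c(F)>\gamma(1+\eps)\opt(X).
\end{equation}
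We show that an expensive state admits a large packing of a single pattern.

A \emph{copy} of $P$ at scale $\Delta$ is a map $\psi$ from the nodes of $P$ to $V$
that sends the root and the leaves to $X$ and satisfies
$d(\psi(x),\psi(\pa(x)))\le\ell_x\Delta$ for every non-root node $x$.

\begin{lemma}\label{lm:copies}
In an expensive state there are a scale $\Delta\in\cD$, a pattern $P\in\cP$, a
linear order on $X$, and
\[
\nu\ge\frac{\eps\,c(F)}{B\,|\cP|\,|\cD|\,\Delta}
\]
copies of $P$ at scale $\Delta$ with the following properties.
\begin{enumerate}
\item[(a)] The terminals at the leaves of all copies are pairwise distinct.
\item[(b)] The terminal at a leaf $x$ is the first terminal of its
$\lambda_x\Delta$-moat.
\item[(c)] In each copy, the terminal at the root precedes the terminals at the
leaves.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Priorities.} Take the sets $K_j$ of Theorem~\ref{thm:bd} and fix $u_0\in X$.
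Number the sets so that each $K_j$ contains a terminal $b_j$ of
$X_{j-1}=\{u_0\}\cup K_1\cup\dots\cup K_{j-1}$. Put $U_j=K_j\setminus X_{j-1}$,
and ignore the indices with $U_j=\emptyset$. At most $n$ indices remain. Order $X$
by listing $u_0$ first and then the sets $U_j$ in order of their indices.

For $u\ne u_0$, let $\tau_u$ be the minimum, over earlier terminals $v$, of the
largest weight on the path from $u$ to $v$ in $S$. Then $u$ is the first terminal
of its $t$-moat exactly when $t\le\tau_u$. So $N(t)-1$ counts the terminals
$u\neq u_0$ with $\tau_u\ge t$. Put $g_j=\sum_{u\in U_j}\tau_u$.
By~\eqref{eq:growth}, $\sum_jg_j=c(F)$.

\emph{Rounding.} Fix $j$ with $g_j>0$, and take an optimal tree for
$\{b_j\}\cup U_j$. By splitting vertices with edges of length zero and bypassing
vertices of degree two, give it the shape of a pattern with root $b_j$ and leaves
$U_j$. It has fewer than $k$ leaves, fewer than $2k$ edges, and total length at
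most $\opt(K_j)$.

Let $\Delta_j$ be the largest number of the form $c(F)/2^i$ that is at most
$\eps g_j/(4k)$. Then $g_j\le B\Delta_j$. Divide each edge length by $\Delta_j$
and round it up. Give each leaf $u$ the level $\lfloor\tau_u/\Delta_j\rfloor$,
which may be zero for the moment. Since $k+2k\gamma\le4k$, the rounded tree
satisfies
\begin{equation}\label{eq:profit}
\Delta_j(\val-\gamma\len)\ \ge\ g_j-\gamma\opt(K_j)-4k\Delta_j
\ \ge\ (1-\eps)g_j-\gamma\opt(K_j).
\end{equation}

\emph{Pruning.} As long as some branch has value at most $\gamma$ times its
length, delete it. This never decreases $\val-\gamma\len$, and it removes all
branches of value zero. Then bypass each non-root node with one child, adding the
two lengths. Every branch of the result has the value and length of a branch that
was present before the bypassing.

So either no edge is left, or we obtain a profitable pattern of value at most
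$g_j/\Delta_j\le B$, together with a copy of it at scale $\Delta_j$. Call $j$
\emph{good} in the second case. If $j$ is not good, or if $g_j=0$, then the
right-hand side of~\eqref{eq:profit} is at most zero. Using Theorem~\ref{thm:bd}
and~\eqref{eq:expensive},
\[
\sum_{j\text{ good}}g_j\ \ge\ \sum_j\bigl((1-\eps)g_j-\gamma\opt(K_j)\bigr)
\ \ge\ (1-\eps)c(F)-\gamma(1+\eps)\opt(X)\ \ge\ 2\eps\,c(F).
\]

\emph{Choosing one pattern.} Discard the good indices with $g_j<\eps c(F)/n$. The
others still have total $g_j$ at least $\eps c(F)$, and their scales satisfy
$\Delta_j\ge g_j/B\ge\eps c(F)/(Bn)$, so they lie in $\cD$. Some pair of a scale
$\Delta$ and a pattern $P$ accounts for a $1/(|\cP||\cD|)$ fraction of this total.
Each index with this pair has $g_j\le B\Delta$, which gives the bound on $\nu$.

Property (a) holds because the sets $U_j$ are disjoint. Property (b) holds because
levels were rounded down. Property (c) holds because $b_j\in X_{j-1}$.
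\end{proof}

Next, we show that a random labeling keeps a constant fraction of these copies.
Put $q=k^{-kB}$.

\begin{lemma}\label{lm:label}
Take $\Delta$, $P$, and $\nu$ from Lemma~\ref{lm:copies}, and let $Z$ be the set of
bases of a random labeling. With probability at least $q/2$, the pair $(P,Z)$ has
a packing of size at least $q\nu/2$.
\end{lemma}
\begin{proof}
Call a copy \emph{kept} if its root terminal is a base and each leaf terminal is
admissible for its leaf. At a level $i\le B$, this prescribes the labels of the
$i\Delta$-moats of the root terminal and of the terminals at leaves with
$\lambda_x\ge i$. These moats are distinct. Indeed, by (b) each of these leaf
terminals is first in its $i\Delta$-moat, and by (c) the root terminal precedes
it. So at most $kB$ labels are prescribed, without conflict, and a copy is kept
with probability at least $q$.

The number of kept copies is at most $\nu$ and has expectation at least $q\nu$. It
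is therefore at least $q\nu/2$ with probability at least $q/2$. Each kept copy
defines an embedding of $(P,Z)$. By (a) and (b), different copies place a leaf $x$
in different $\lambda_x\Delta$-moats. Hence these embeddings form a packing.
\end{proof}

\section{Packing and Boosting}\label{sec:pack}

This section shows how to find a large valid move whenever a large packing exists.
Fix a state, a scale, and a labeling. Until Section~\ref{sec:search}, also fix a
pair $(Q,Z)$ in which $Q$ has more than one edge. The word ``node'' will mean a
non-root node of $Q$.

We maintain a set of \emph{live} sites for every node. At the start, all sites are
live except the sites of $\tp$ at distance more than $\ell_{\tp}\Delta$ from $Z$.
Later we only kill sites. Let $\cE$ be the set of embeddings that use only live
sites. Note that $|\cE|\le n^{2k}$.

\begin{definition}[Ball and Degree]
For a node $x\ne\tp$ and a vertex $h$, let $\Ball_x(h)$ be the set of live sites
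$s$ of $x$ with $d(h,s)\le\ell_x\Delta$. The \emph{degree} of this ball is
\[
\deg(x,h)=|\{\varphi\in\cE:\ \varphi(x)\in\Ball_x(h)\}| .
\]
\end{definition}

The degree counts all embeddings that place $x$ within reach of $h$, whether or
not they place $\pa(x)$ at $h$. Killing sites never raises a degree.

\subsection{Estimating Degrees}

For a live site $s$ of $x$, let $\down(x,s)$ be the number of ways to embed the
descendants of $x$ at live sites, given that $x$ is placed at $s$. Let $\up(x,s)$
be the corresponding number for the nodes outside the subtree of $x$. For
$x\neq\tp$, put $\mass(x,h)=\sum_{s\in\Ball_x(h)}\down(x,s)$. We have
$\down=1$ at the leaves and $\up=1$ at $\tp$. If $x$ has children $y$ and $y'$,
then
\begin{align}
\down(x,h)&=\mass(y,h)\,\mass(y',h),\label{eq:down}\\
\up(y,s)&=\sum_{h:\ s\in\Ball_y(h)}\up(x,h)\,\mass(y',h),\label{eq:up}
\end{align}
where $h$ is a live site of $x$. Finally, for $x\ne\tp$ and every vertex $h$,
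\begin{equation}\label{eq:deg}
\deg(x,h)=\sum_{s\in\Ball_x(h)}\up(x,s)\down(x,s).
\end{equation}

The next lemma applies Cohen's size estimation~\cite{Coh97} to these sums.

\begin{lemma}\label{lm:estimate}
In $\Ot(m)$ time one can compute estimates of all degrees that, with high
probability, are correct within a factor of $2$. An estimate is zero if and only
if the degree is zero.
\end{lemma}
\begin{proof}
Every sum above has the following form. We are given two families, each consisting
of disjoint vertex sets, and a radius $r$. Each set $s$ of the first family has a
weight $\alpha(s)$ that is zero or lies between $1$ and $n^{O(1)}$. For each set
$s'$ of the second family we want
$\Sigma(s')=\sum_{s:\,d(s,s')\le r}\alpha(s)$.

One run of Dijkstra's algorithm from all sets of positive weight finds the sums
that are zero. For the others, try each of the $O(\log n)$ relevant powers of two
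$b$. Sample every $s$ independently with probability $1-e^{-\alpha(s)/b}$. One run
of Dijkstra's algorithm tells every $s'$ whether a sampled set lies within distance
$r$. This happens with probability $1-e^{-\Sigma(s')/b}$.

With $O(\log n)$ repetitions we learn all these probabilities up to any constant
additive error, with high probability. For each $s'$, some $b$ has
$\Sigma(s')/b\in[1/2,1]$, so its empirical probability lies in $[0.35,0.7]$.
Solving for $\Sigma(s')$ at any $b$ with an empirical probability in this interval
gives an arbitrarily small constant relative error. We always round an estimate of
a nonzero sum into the range $[1,n^{2k}]$, which contains the true count.

Now evaluate $\mass$ and~\eqref{eq:down} from the leaves upward,
then~\eqref{eq:up} downward, and then~\eqref{eq:deg}. This takes a constant number
of products and sums of nonnegative terms. So the errors compound to at most a
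factor of $2$ if the error of each step is a small enough constant.
\end{proof}

\subsection{Packing When Degrees Are Small}

We now show that small degrees allow us to find a large packing by sampling sites.

\begin{lemma}\label{lm:sample}
Suppose $\cE\ne\emptyset$ and all degrees are at most $D$, where
$1\le D\le n^{2k}$. In $\Ot(m)$ time one can find a nonempty packing that, with
high probability, has size at least $|\cE|/(D\cdot O(\log n)^{2k})$.
\end{lemma}
\begin{proof}
Let $a<2k$ be the number of nodes, and put $\rho=2^{-a-2}$.

\emph{The algorithm.} A \emph{rate vector} assigns to each node $x$ a power of two
$r_x$ between $2^{-2k-2}n^{-2k}$ and $1$. There are $\Lambda=O(\log n)^{2k}$ rate
vectors. For each of them, repeat the following trial $\Theta(\log n)$ times, and
return the largest packing found in any trial.

Sample every live site of every node $x$ with probability $r_x$, independently for
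all pairs of a node and a site. An embedding \emph{survives} if all its sites are
sampled. Going from the leaves upward, find the sampled sites that extend to a
surviving embedding of their subtree. This takes one run of Dijkstra's algorithm
per node, and it gives each such site a pointer to a suitable site for each child.
Follow the pointers to list one surviving embedding for each such site of $\tp$.
Then greedily select a maximal packing from this list.

The vector of all ones gives a nonempty packing. Call a surviving embedding
\emph{isolated} if no other surviving embedding agrees with it at any node. Every
isolated embedding is listed and selected. So it suffices to show that some rate
vector yields many isolated embeddings.

\emph{Rates of an embedding.} For $\varphi\in\cE$, define
\[
\mu_{\tp}=D,\qquad
\mu_x=\mass(x,\varphi(\pa(x)))\ \text{ for }x\ne\tp,\qquad
\pi_x=\frac{\down(x,\varphi(x))}{\mu_x}.
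\]
We have $n^{-2k}\le\pi_x\le1$. For $x=\tp$, the upper bound holds because all
embeddings with top site $\varphi(\tp)$ are counted by $\deg(y,\varphi(\tp))$,
where $y$ is a child of $\tp$.

Let $J$ be a nonempty connected set of nodes with highest node $y$. Let
$\partial J$ be the set of nodes outside $J$ whose parent is in $J$.
By~\eqref{eq:down}, the product of the rates telescopes:
\begin{equation}\label{eq:tele}
\prod_{x\in J}\pi_x=\frac{1}{\mu_y}\prod_{z\in\partial J}\mu_z .
\end{equation}
In particular, the product over all nodes is $1/D$. Call $J$ \emph{proper} if it is
not the set of all nodes. Let $c_J(\varphi)$ be the number of embeddings in $\cE$
that agree with $\varphi$ outside $J$.

\emph{Claim: for every proper $J$, the average of
$c_J(\varphi)\prod_{x\in J}\pi_x$ over $\varphi\in\cE$ is at most $1$.}

Let $T$ be the set of nodes in the subtrees rooted at $\partial J$, and fix the
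values of $\varphi$ outside $T$. This determines $\mu_y$ and all $\mu_z$ with
$z\in\partial J$. There are exactly $\prod_{z\in\partial J}\mu_z$ ways to complete
$\varphi$ on $T$. Sum $c_J(\varphi)$ over these completions. An embedding
$\varphi'$ is counted at most once in this sum, since it determines the completion.
We show that the sum is at most $\mu_y$.
\begin{itemize}
\item Suppose $y\ne\tp$. Then $J\cup T$ is the subtree of $y$, and every counted
$\varphi'$ agrees with the fixed values outside this subtree. There are $\mu_y$
such embeddings.
\item Suppose $y=\tp$. Since $J$ is proper, there is a node $z\in\partial J$. Every
counted $\varphi'$ has $\varphi'(z)\in\Ball_z(\varphi(\pa(z)))$. There are at most
$D=\mu_y$ such embeddings.
\end{itemize}
So the average of $c_J$ over the completions is at most
$\mu_y/\prod_{z\in\partial J}\mu_z$. With~\eqref{eq:tele}, this proves the claim.

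\emph{Isolation.} Call $\varphi$ \emph{light} if
$\sum_{J\text{ proper}}c_J(\varphi)\prod_{x\in J}\pi_x\le2^{a+1}$. There are fewer
than $2^a$ sets $J$. By the claim and Markov's inequality, at least half of the
embeddings are light. Associate with each light $\varphi$ the rate vector in which
$r_x$ is the largest power of two not exceeding $\rho\pi_x$. Some rate vector is
associated with a set $\cC$ of at least $|\cE|/(2\Lambda)$ light embeddings.
Consider a trial with this vector. Each $\varphi\in\cC$ survives with probability
\[
\theta=\prod_xr_x\ge(\rho/2)^a/D .
\]

Condition on the survival of $\varphi\in\cC$. Suppose another surviving embedding
$\varphi'$ agrees with $\varphi$ at some node. Let $J$ be a connected component of
the set of nodes where they differ. Then $J$ is proper. The map that equals
$\varphi'$ on $J$ and $\varphi$ elsewhere is a surviving embedding, because
$\varphi$ and $\varphi'$ agree at all neighbors of $J$.

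For a given $J$, at most $c_J(\varphi)$ embeddings differ from $\varphi$ exactly on
$J$. Each survives with conditional probability
$\prod_{x\in J}r_x\le\rho\prod_{x\in J}\pi_x$. By the union bound, $\varphi$ fails
to be isolated with conditional probability at most $\rho\,2^{a+1}=1/2$.

\emph{Amplification.} Let $I$ be the number of isolated members of $\cC$. We have
shown that
\[
\mathbb{E}[I]\ \ge\ \frac{\theta|\cC|}{2}\ \ge\
\frac{(\rho/2)^a\,|\cE|}{4\Lambda D}.
\]
If $\mathbb{E}[I]<1$, any nonempty packing is large enough. Otherwise, note that
two isolated embeddings differ at every node, and two such embeddings both survive
with probability $\theta^2$. Hence
\[
\mathbb{E}[I^2]\le\mathbb{E}[I]+(\theta|\cC|)^2\le5\,\mathbb{E}[I]^2 .
\]
By the Paley--Zygmund inequality, $I\ge\mathbb{E}[I]/2$ with probability at least
$1/20$. So with high probability this happens in one of the trials.
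\end{proof}

\subsection{Lowering Degrees by Boosts}

\emph{Choosing $h$ as a hub for $x$} means killing all sites in $\Ball_x(h)$. The
next lemma shows that few hubs suffice to halve the degrees.

\begin{lemma}\label{lm:hubs}
Let $D\ge1$. In $\Ot(m)$ time one can choose hubs, all within distance $B\Delta$ of
$X$, so that the following holds with high probability. All degrees become at most
$D/2$, and the number of hubs is $O(\log^2n)\cdot(|\cE|/D+1)$, where $\cE$ is the
family before the call.
\end{lemma}
\begin{proof}
Treat the nodes $x\ne\tp$ one at a time. Start with all vertices as
\emph{candidates}. For $i=0,1,\dots,\lceil\log_2n\rceil$, do the following.
\begin{enumerate}
\item Estimate the degrees by Lemma~\ref{lm:estimate}. Permanently discard each
candidate $h$ whose estimate of $\deg(x,h)$ is below $D/4$.
\item Choose each remaining candidate as a hub for $x$, independently with
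probability $p_i=\min\{1,2^i/n\}$. One run of Dijkstra's algorithm kills their
balls.
\end{enumerate}

A hub $h$ has positive degree when it is chosen. Follow an embedding counted by
this degree from $x$ down to a leaf. This shows
$d(h,X)\le\len(Q)\Delta\le B\Delta$.

Assume now that all estimates are correct. A discarded candidate has degree below
$D/2$ from then on. In the last iteration $p_i=1$, so every candidate that is never
discarded ends with degree zero. This proves the bound on the degrees.

It remains to count the hubs. Let $b$ be a large constant. We claim that with high
probability, in Step~2 of each iteration $i$, every live site of $x$ lies in the
balls of at most $b\ln n/p_i$ candidates. For $i=0$ this is trivial. For $i\ge1$,
a site that violates the claim was within reach of at least $b\ln n/(2p_{i-1})$
candidates in the previous iteration. Such a site stays live with probability at
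most $n^{-b/2}$.

Let $C_i$ be the set of candidates in Step~2 of iteration $i$. Each has degree at
least $D/8$. By the claim, each embedding is counted in at most $b\ln n/p_i$ of
these degrees. Hence
\[
|C_i|\cdot\frac D8\le|\cE|\cdot\frac{b\ln n}{p_i},
\qquad\text{that is,}\qquad
p_i|C_i|\le\frac{8b\ln n\cdot|\cE|}{D}.
\]
By the Chernoff bound, iteration $i$ chooses $O(\log n)\cdot(|\cE|/D+1)$ hubs with
high probability. Summing over the iterations and the nodes completes the proof.
\end{proof}

Alternating the last two lemmas gives the main statement of this section.

\begin{lemma}[Pack or Boost]\label{lm:pob}
There is a number $L=O(\log n)^{2k+3}$, with $L\ge1$, such that the following
holds. In $\Ot(m)$ time one can compute a packing $\cM$ of $(Q,Z)$ and a set $H$ of
vertices within distance $B\Delta$ of $X$. With high probability,
\begin{enumerate}
\item[(i)] $|H|\le L|\cM|$, and
\item[(ii)] every embedding $\varphi$ of $(Q,Z)$ has a node $x\ne\tp$ with
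$d(H,\varphi(x))\le\ell_x\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Start with $D=n^{2k}$, which bounds all degrees. While $D\ge1$ and
$\cE\ne\emptyset$, compute a packing by Lemma~\ref{lm:sample}, choose hubs by
Lemma~\ref{lm:hubs}, and halve $D$. Return the largest packing found, or the empty
packing if there was no iteration, and the set $H$ of all hubs. There are
$O(\log n)$ iterations, and Lemma~\ref{lm:estimate} tests whether $\cE$ is empty.

With high probability, all degrees are at most $D$ at the start of every iteration.
In each iteration we then have $|\cE|/D+1\le O(\log n)^{2k}\cdot|\cM|$, which
gives (i). At the end $\cE$ is empty, because a nonempty family has a degree of at
least $1$. So every embedding uses a site that some hub killed, which gives (ii).
\end{proof}

\subsection{Finding a Valid Move}\label{sec:search}

Algorithm~\ref{alg:search} uses the hubs as anchors for the branches of $Q$. Each
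call starts with a fresh set of live sites. There are $O(1)$ calls in total, so the
procedure takes $\Ot(m)$ time.

\begin{algorithm}[ht]
\caption{Search}\label{alg:search}
\textbf{Input:} A branch $Q$ of $P$ and a set $Z$ of anchors.\\
\textbf{Output:} A list of moves.
\begin{algorithmic}[1]
\Procedure{Search}{$Q,Z$}
  \If{$Q$ has one edge}
    \State Let $\cM$ be the set of all embeddings of $(Q,Z)$
    \Comment{One run of Dijkstra's algorithm}
    \State Output $(Q,\cM,Z)$
  \Else
    \State Compute $\cM$ and $H$ by Lemma~\ref{lm:pob}
    \State Output $(Q,\cM,Z)$
    \For{every node $x\ne\tp$ of $Q$}
      \State $\textsc{Search}(Q_x,H)$
    \EndFor
  \EndIf
\EndProcedure
\end{algorithmic}
\end{algorithm}

Put $A=2kL/\delta$. The \emph{height} of a pattern is the largest number of edges
on a path from its root to a leaf. It is at most $k$.

\begin{lemma}\label{lm:search}
Suppose $Q$ has height at most $j$ and $(Q,Z)$ has a packing of size at least
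$\nu>0$. With high probability, $\textsc{Search}(Q,Z)$ outputs a move
$(Q',\cM',Z')$ such that $|\cM'|\ge\nu/A^{j}$, and either $Z'=Z$ or
$|Z'|\le\delta|\cM'|$.
\end{lemma}
\begin{proof}
We use induction on $j$. If $Q$ has one edge, the set of all its embeddings is a
packing, and the claim holds. Otherwise, let $\cM$ and $H$ be the result of
Lemma~\ref{lm:pob}. If $|\cM|\ge\nu/A^j$, the first move that is output suffices.
So assume $|\cM|<\nu/A^j$. By property (i),
\begin{equation}\label{eq:fewhubs}
|H|\le\frac{L\nu}{A^j}=\delta\cdot\frac{\nu}{2kA^{j-1}} .
\end{equation}

Apply property (ii) to each embedding of the given packing. For some node
$x\neq\tp$, at least $\nu/(2k)$ of them satisfy $d(H,\varphi(x))\le\ell_x\Delta$.
Their restrictions to the subtree of $x$ form a packing of $(Q_x,H)$, and $Q_x$ has
height at most $j-1$. By induction, $\textsc{Search}(Q_x,H)$ outputs a move with
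\[
|\cM'|\ge\frac{\nu}{2kA^{j-1}}\ge\frac{\nu}{A^j},
\]
and either $|Z'|\le\delta|\cM'|$ or $Z'=H$. In the second case,
\eqref{eq:fewhubs} again gives $|Z'|\le\delta|\cM'|$.
\end{proof}

Every anchor set in a recursive call lies within distance $B\Delta$ of $X$. So when
the first call has the bases as its anchors, the move in Lemma~\ref{lm:search} is
valid.

\section{Approximation for Steiner Tree: Proof of Theorem~\ref{thm:main}}
\label{sec:final}

We set the threshold in Algorithm~\ref{alg:main} to
\[
\Gamma=\frac{2A^{k}B\,|\cP|\,|\cD|}{q\,\eps}=(\log n)^{O(k^2)} .
\]

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Feasibility and running time.} The algorithm applies only valid moves, so it
always holds a state. By Lemma~\ref{lm:state}, it returns a Steiner tree of cost at
most $c(F)$.

By Lemmas~\ref{lm:move} and~\ref{lm:state}, each applied move lowers $\Phi$ by at
least $\eps c(F)/(4\Gamma)\ge\eps\opt(R)/(4\Gamma)$. The potential starts at no
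more than $2\opt(R)$ and stays nonnegative. So there are at most $8\Gamma/\eps$
moves. Each round computes $O(\log^2n)$ labelings, runs \textsc{Search} for each,
and applies at most one move. This takes $\Ot(m)$ time. The total is
$O(m(\log n)^{O(k^2)})$, regardless of the random choices.

\emph{Total loss.} The potential falls by at most $2\opt(R)$ over the whole run. By
Lemma~\ref{lm:move}, every state therefore satisfies
\begin{equation}\label{eq:loss}
\opt(X)\le(1+2\eps)\opt(R).
\end{equation}

\emph{Termination.} Consider a round that starts in an expensive state, and take
$\Delta$, $P$, and $\nu$ from Lemma~\ref{lm:copies}. By Lemma~\ref{lm:label}, with
high probability one of the $\Theta(\log n)$ labelings for this scale and pattern
admits a packing of size at least $q\nu/2$ anchored at the bases. By
Lemma~\ref{lm:search}, with high probability \textsc{Search} then outputs a valid
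move with
\[
|\cM|\Delta\ \ge\ \frac{q\nu\Delta}{2A^k}\ \ge\
\frac{q\,\eps\,c(F)}{2A^kB\,|\cP|\,|\cD|}\ =\ \frac{c(F)}{\Gamma}.
\]
So the algorithm does not stop in this round. By a union bound over the rounds,
with high probability the final state is not expensive.

\emph{Approximation factor.} In that case \eqref{eq:expensive} fails. Together
with~\eqref{eq:loss}, this gives
\[
c(F)\ \le\ \frac{\gamma(1+\eps)}{1-3\eps}\,\opt(X)
\ \le\ \ln4\cdot\frac{(1+\eps)^2(1+2\eps)}{1-3\eps}\,\opt(R)
\ =\ (\ln4+O(\eps))\opt(R),
\]
where the constant in $O(\eps)$ is absolute. Rescaling $\eps$ proves the theorem.
\end{proof}

\begin{thebibliography}{AGHJM25}
\small

\bibitem[AGHJM25]{AGHJM25}
A.~Ahmadi, I.~Gholami, M.~Hajiaghayi, P.~Jabbarzade, and M.~Mahdavi.
Breaking a long-standing barrier: $2-\eps$ approximation for Steiner forest.
In \emph{FOCS}, 2025.

\bibitem[AKR95]{AKR95}
A.~Agrawal, P.~Klein, and R.~Ravi.
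When trees collide: An approximation algorithm for the generalized Steiner problem
on networks. \emph{SIAM J. Comput.}, 24(3), 1995.

\bibitem[AYZ95]{AYZ95}
N.~Alon, R.~Yuster, and U.~Zwick. Color-coding. \emph{J. ACM}, 42(4), 1995.

\bibitem[BD97]{BD97}
A.~Borchers and D.-Z. Du. The $k$-Steiner ratio in graphs.
\emph{SIAM J. Comput.}, 26(3), 1997.

\bibitem[BGRS13]{BGRS13}
J.~Byrka, F.~Grandoni, T.~Rothvo{\ss}, and L.~Sanit\`a.
Steiner tree approximation via iterative randomized rounding.
\emph{J. ACM}, 60(1), 2013. Preliminary version in \emph{STOC}, 2010.

\bibitem[BGT24]{BGT24}
J.~Byrka, F.~Grandoni, and V.~Traub.
The bidirected cut relaxation for Steiner tree has integrality gap smaller than 2.
In \emph{FOCS}, 2024.

\bibitem[BRS94]{BRS94}
B.~Berger, J.~Rompel, and P.~W. Shor.
Efficient NC algorithms for set cover with applications to learning and geometry.
\emph{J. Comput. Syst. Sci.}, 49(3), 1994.

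\bibitem[CC08]{CC08}
M.~Chleb\'ik and J.~Chleb\'ikov\'a.
The Steiner tree problem on graphs: Inapproximability results.
\emph{Theor. Comput. Sci.}, 406(3), 2008.

\bibitem[CHLP01]{CHLP01}
R.~Cole, R.~Hariharan, M.~Lewenstein, and E.~Porat.
A faster implementation of the Goemans--Williamson clustering algorithm.
In \emph{SODA}, 2001.

\bibitem[CKT23]{CKT23}
Y.~Chen, S.~Khanna, and Z.~Tan.
Query complexity of the metric Steiner tree problem. In \emph{SODA}, 2023.

\bibitem[Coh97]{Coh97}
E.~Cohen.
Size-estimation framework with applications to transitive closure and
reachability. \emph{J. Comput. Syst. Sci.}, 55(3), 1997.

\bibitem[DW71]{DW71}
S.~E. Dreyfus and R.~A. Wagner. The Steiner problem in graphs.
\emph{Networks}, 1(3), 1971.

\bibitem[GT26]{GT26}
A.~Gupta and V.~Traub.
Steiner forest: A simplified better-than-2 approximation. arXiv:2511.18460.

\bibitem[GW95]{GW95}
M.~X. Goemans and D.~P. Williamson.
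A general approximation technique for constrained forest problems.
\emph{SIAM J. Comput.}, 24(2), 1995.

\bibitem[KMB81]{KMB81}
L.~Kou, G.~Markowsky, and L.~Berman. A fast algorithm for Steiner trees.
\emph{Acta Informatica}, 15, 1981.

\bibitem[KZ97]{KZ97}
M.~Karpinski and A.~Zelikovsky.
New approximation algorithms for the Steiner tree problems.
\emph{J. Comb. Optim.}, 1(1), 1997.

\bibitem[Meh88]{Meh88}
K.~Mehlhorn. A faster approximation algorithm for the Steiner problem in graphs.
\emph{Inf. Process. Lett.}, 27(3), 1988.

\bibitem[MRTV25]{MRTV25}
S.~Mahabadi, M.~Roghani, J.~Tarnawski, and A.~Vakilian.
Sublinear metric Steiner tree via improved bounds for set cover.
In \emph{ITCS}, 2025.

\bibitem[PT26]{PT26}
P.~Paschmanns and V.~Traub.
The bidirected cut relaxation for Steiner tree: Better integrality gap bounds and
the limits of moat growing. arXiv:2602.19879.

\bibitem[RZ05]{RZ05}
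G.~Robins and A.~Zelikovsky. Tighter bounds for graph Steiner tree approximation.
\emph{SIAM J. Discrete Math.}, 19(1), 2005.

\bibitem[TZ22]{TZ22}
V.~Traub and R.~Zenklusen.
Local search for weighted tree augmentation and Steiner tree. In \emph{SODA}, 2022.

\bibitem[Zel93a]{Zel93a}
A.~Zelikovsky. An 11/6-approximation algorithm for the network Steiner problem.
\emph{Algorithmica}, 9(5), 1993.

\bibitem[Zel93b]{Zel93b}
A.~Zelikovsky.
A faster approximation algorithm for the Steiner tree problem in graphs.
\emph{Inf. Process. Lett.}, 46(2), 1993.

\end{thebibliography}

\end{document}
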